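\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsfonts,latexsym,cite}

\newcommand{\qed}{\hfill $\Box $}
\newcommand{\pf}{\noindent {\bf Proof.} }
\newcommand{\one}{\mathbf{1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{Decomposing regular hypergraphs into perfect matchings and Hamilton cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $k\ge 3$ and $\varepsilon>0$ be fixed, and let $H$ be a $D$-regular $k$-uniform hypergraph on $n$ vertices, where $n$ is sufficiently large. We show that $H$ can be decomposed into perfect matchings if $k\mid n$ and $D\ge (1/2+\varepsilon){n-1\choose k-1}$, and that $H$ can be decomposed into tight Hamilton cycles if $k\mid D$ and its minimum codegree is at least $(2/3+\varepsilon)n$. The constant $1/2$ is best possible for every $k$, and the constant $2/3$ is best possible for $k=3$. The second result proves, for large $n$, the conjecture of Bailey and Stevens on Hamilton decompositions of complete hypergraphs.
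\end{abstract}

\section{Introduction}

A {\it $k$-uniform hypergraph}, or {\it $k$-graph}, $H$ consists of a vertex set $V(H)$ and a family of $k$-subsets of $V(H)$ called {\it edges}. We often identify $H$ with its edge set, and we write $e(H)$ for the number of edges and $H[U]$ for the subgraph induced by $U$. The {\it degree} $d_H(T)$ of a set $T$ of vertices counts the edges that contain $T$. The smallest and the largest degree of an $l$-set are denoted by $\delta_l(H)$ and $\Delta_l(H)$, and $\delta_{k-1}(H)$ is the {\it minimum codegree}. We call $H$ {\it $D$-regular} if every vertex has degree $D$.

A {\it matching} is a set of disjoint edges, and it is {\it perfect} if it covers $V(H)$. A {\it tight cycle} is a $k$-graph whose vertices can be ordered cyclically so that its edges are the sets of $k$ consecutive vertices. It is a {\it Hamilton cycle} of $H$ if it is a spanning subgraph of $H$. A {\it decomposition} of $H$ is a partition of its edge set, and a decomposition into perfect matchings is a {\it $1$-factorization}.

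Degree conditions that force these structures have been studied for a long time. R\"odl, Ruci\'nski, and Szemer\'edi determined the codegree threshold for perfect matchings \cite{RRS09}, and showed that minimum codegree $(1/2+\varepsilon)n$ forces a tight Hamilton cycle \cite{RRS08}. Khan \cite{Kh16} found the vertex degree threshold for perfect matchings in 4-graphs, and Lu, Wang, and Yu \cite{LWY} extended his theorem to rainbow matchings. Following the recent proofs of Feige's conjecture, the thresholds for a perfect matching are now known for every uniformity, see \cite{MS,Exact}.

These results produce one spanning structure. One would like to know when {\it all} edges can be partitioned into such structures, for which it is necessary that $H$ be regular. For graphs, this is the subject of the 1-factorization conjecture and the Hamilton decomposition conjecture. Perkovic and Reed \cite{PR} proved that every large regular graph of even order $n$ and degree at least $(1/2+\varepsilon)n$ has a 1-factorization, and Csaba, K\"uhn, Lo, Osthus, and Treglown \cite{CKLOT} proved both conjectures for large $n$.

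Much less is known for $k\ge 3$. Baranyai \cite{Ba75} proved that the complete $k$-graph $K_n^k$ has a 1-factorization whenever $k\mid n$, and Keevash \cite{Ke} extended this, for large $n$, to quasirandom regular $k$-graphs. Bailey and Stevens \cite{BS} conjectured that $K_n^k$ can be decomposed into tight Hamilton cycles if and only if $n$ divides ${n\choose k}$. When $n$ and $k$ are coprime, this is a case of the older wreath conjecture of Baranyai and Katona \cite{Ba79,Ka91}. Approximate decompositions, which leave $o(n^k)$ edges uncovered, were obtained by Frieze, Krivelevich, and Loh \cite{FKL} for $k=3$ and by Bal and Frieze \cite{BF} for all $k$. Glock, K\"uhn, and Osthus \cite{GKO} raised the problem of decomposing regular $k$-graphs of large minimum codegree. The closest earlier result is due to Joos, K\"uhn, and Sch\"ulke \cite{JKS}, who showed that every regular $k$-graph with minimum codegree at least $(1/2+\varepsilon)n$ has an approximate decomposition into tight Hamilton cycles.

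In this paper, we obtain exact decompositions of both kinds. For perfect matchings, no codegree condition is needed.

\begin{theorem}\label{main1}
Let $k\ge 2$ and $\varepsilon>0$, and let $n$ be sufficiently large with $k\mid n$. Then every $D$-regular $k$-graph on $n$ vertices with $D\ge (1/2+\varepsilon){n-1\choose k-1}$ has a $1$-factorization.
\end{theorem}

\begin{theorem}\label{main2}
Let $k\ge 3$ and $\varepsilon>0$, and let $n$ be sufficiently large. Let $H$ be a $D$-regular $k$-graph on $n$ vertices with $k\mid D$ and $\delta_{k-1}(H)\ge (2/3+\varepsilon)n$. Then $H$ has a decomposition into tight Hamilton cycles.
\end{theorem}

The condition $k\mid D$ is necessary, as tight cycles are $k$-regular. For $K_n^k$ it says that $n$ divides ${n\choose k}$, so the conjecture of Bailey and Stevens holds for large $n$.

\begin{corollary}
For $k\ge 3$ and sufficiently large $n$, $K_n^k$ has a decomposition into tight Hamilton cycles if and only if $n$ divides ${n\choose k}$.
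\end{corollary}

The constant $1/2$ in Theorem~\ref{main1} cannot be lowered, even if we ask for just one perfect matching. Split the vertex set into $A$ and $B$. For even $k$, let $n/k$ be odd and $|A|=|B|$, and take all $k$-sets $e$ with $|e\cap A|\not\equiv k/2 \pmod 2$. For odd $k$, let $|A|$ be an odd multiple of $k$ close to $(1/2-\delta)n$ for a small $\delta>0$, and take all $k$-sets $e$ with $|e\cap A|$ even. In the latter case the vertices of $B$ have slightly larger degree than those of $A$, and we equalize the degrees by deleting perfect matchings of $B$, using Baranyai's theorem. Both $k$-graphs are regular and have density close to $1/2$, and parity rules out a perfect matching.

For $k=3$, the constant $2/3$ in Theorem~\ref{main2} cannot be lowered either. This follows from a construction of Piga and Sanhueza-Matamala \cite{PS23}, which we recall in a regular form. Let $q$ be large and not divisible by 3. Give each of the labels $0,1,2$ to $3q$ vertices, and take all triples whose label sum is not divisible by 3. Delete three disjoint perfect matchings: two made of edges of types $001,112,220$, and one made of edges of types $011,122,200$. The resulting 3-graph is regular, has degree divisible by 3, and has minimum codegree at least $2n/3-5$. The label sums of its edges that avoid the label 0 add up to $-4q\not\equiv 0\pmod 3$. But within any one tight cycle these sums add up to $0$ modulo 3, because a maximal run of at least three nonzero labels is either the whole cycle, or begins and ends with two equal labels. We do not know whether $2/3$ is best possible for $k\ge 4$.

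We deduce Theorem~\ref{main1} from a statement that applies at any positive density. Write $S+v$ for $S\cup\{v\}$, and let $N_H(v)$ be the family of $(k-1)$-sets $S$ with $S+v\in H$. A $k$-graph $H$ on $n$ vertices is {\it $\varepsilon$-linked} if $|N_H(u)\cap N_H(v)|\ge \varepsilon n^{k-1}$ for all distinct vertices $u,v$. If $n$ is large and $\delta_1(H)\ge(1/2+\varepsilon){n-1\choose k-1}$, then $H$ is $(\varepsilon/k!)$-linked. In particular, minimum codegree $0.6n$ makes $H$ $(0.1/k!)$-linked.

\begin{theorem}\label{general}
Let $k\ge 2$ and $\varepsilon>0$, and let $n$ be sufficiently large with $k\mid n$. Then every regular $\varepsilon$-linked $k$-graph on $n$ vertices has a $1$-factorization.
\end{theorem}

In both proofs we set aside a sparse absorber, decompose most of the other edges, and absorb what remains. The main device is a bounded set of vertices that is shared by several of the spanning structures and can be covered in several edge-disjoint ways, each of which picks up a prescribed extra vertex or none. These coverings may be handed out in any order. So a structure can change the set of vertices it covers while every edge of the absorber is still used exactly once.

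Section 2 contains tools for both proofs. In Section 3 we find approximate 1-factorizations. In Section 4 we prove Theorem~\ref{general} by splitting the leftover into pieces with prescribed bounded degrees and absorbing each piece with K\H{o}nig's edge coloring theorem. In Section 5 we build the absorber for Hamilton cycles. There we apply a theorem of Lo, Piga, and Sanhueza-Matamala \cite{LPS} on decompositions into short cycles to subgraphs of bounded order. The idea of preparing a separate gadget for each member of a sparse list of possible pieces comes from the refined absorption method of Delcourt and Postle \cite{DP}. In Section 6 we cover most edges by short paths, and in Section 7 we prove Theorem~\ref{main2}.

\section{Switches and templates}

Throughout, $k$ is fixed and all constants may depend on it. We write $a\ll b$ if $a$ is sufficiently small in terms of $b$, and we use the inequalities of Chernoff, Hoeffding, and McDiarmid in their standard forms, see \cite{JLR}. We view $d_G$ as a vector indexed by $V(G)$. For such a vector $x$, let $\|x\|=\max_v|x(v)|$ and $\Sigma x=\sum_v x(v)$. The unit vector at $v$ is $\one_v$.

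A {\it $uv$-switch} in a $k$-graph is a pair of edges of the form $S+u$, $S+v$. Exchanging one of them for the other moves one unit of degree between $u$ and $v$.

\begin{lemma}\label{switch}
For $\varepsilon,K>0$ there is $K'$ such that the following holds for large $m$. Let $G$ be an $\varepsilon$-linked $k$-graph on $m$ vertices, and let $\Gamma$ be a loopless multigraph on $V(G)$ with maximum degree at most $K$. Then $G$ contains edge-disjoint switches, one $uv$-switch for each edge $uv$ of $\Gamma$, whose union has maximum vertex degree at most $K'$.
\end{lemma}

\pf We choose the switches in turn, never using a set $S$ that contains a {\it full} vertex, that is, one lying in $K_1=\lceil 2kK/\varepsilon\rceil$ of the earlier sets $S$. So all degrees stay at most $2K_1+K$. There are at most $\varepsilon m/4$ full vertices, and they exclude at most $\varepsilon m^{k-1}/4$ members of $N_G(u)\cap N_G(v)$. For only boundedly many $S$ has $S+u$ or $S+v$ been used. Hence a choice always exists. \qed

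\medskip

Switches also correct fractional degrees. Local corrections of this kind are common in design theory, see \cite{GKLO}.

\begin{lemma}\label{frac}
For $\varepsilon>0$ there is $C$ such that, for every $\varepsilon$-linked $k$-graph $G$ on $m$ vertices and every $x\in\mathbb{R}^{V(G)}$, there is $g:G\to\mathbb{R}$ with $\sum_{e\ni v}g(e)=x(v)$ for all $v$ and $|g(e)|\le C\|x\|/m^{k-1}$ for all $e$.
\end{lemma}

\pf Give every edge the weight $\Sigma x/(k\,e(G))$, whose absolute value is at most $\|x\|/(\varepsilon m^{k-1})$. It remains to realize a vector $y$ with $\Sigma y=0$ and $\|y\|\le(1+1/\varepsilon)\|x\|$. We have $y=\sum_{u\ne v}(y(u)/m)(\one_u-\one_v)$. For each ordered pair $(u,v)$, divide the amount $y(u)/m$ equally among the sets $S\in N_G(u)\cap N_G(v)$, adding each share to $S+u$ and subtracting it from $S+v$. An edge is affected by at most $2km$ pairs, each time by at most $\|y\|/(\varepsilon m^k)$. \qed

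\medskip

There is an absolute constant $h$ such that, for every large $m$, some $h$-regular graph on $m$ vertices has at least $\min\{|U|,m-|U|\}$ edges leaving each vertex set $U$, see \cite{Bo88}. Let $\Gamma_m^K$ be obtained from this graph by replacing each edge with $2K$ parallel edges. If $x$ is an integer vector with $\Sigma x=0$ and $\|x\|\le K$, then by the max-flow min-cut theorem the original graph carries an integer flow, of size at most $K$ on each edge, with net inflow $x(v)$ at each $v$. Orient $K+\varphi$ copies of an edge carrying flow $\varphi$ along the flow and the other copies against it. This shows that, for all such $x$,
\begin{equation}\label{orient}
\Gamma_m^K \mbox{ has an orientation in which each } v \mbox{ has indegree } Kh+x(v).
\end{equation}

\begin{lemma}\label{balance}
For $\varepsilon>0$ and a positive integer $K$ there is $K'$ such that every sufficiently large $\varepsilon$-linked $k$-graph $G$ has subgraphs $X_0\subseteq X$ with $\Delta_1(X)\le K'$ and the following property. For every integer vector $x$ with $\|x\|\le K$ and $k\mid \Sigma x$, some $X'\subseteq X$ satisfies $d_{X'}=d_{X_0}+x$.
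\end{lemma}

\pf Let $m=|V(G)|$. Lemma~\ref{switch}, applied to $K$ copies of a spanning cycle, gives $Y\subseteq G$ with $2Km$ edges and $\Delta_1(Y)\le K_1$ for a constant $K_1$. Let $Y_0$ consist of $Km$ of these edges. Apply Lemma~\ref{switch} to $G-Y$ and $\Gamma=\Gamma_m^{K+K_1}$, and let $X$ be the union of $Y$ and the resulting switches. An orientation of $\Gamma$ selects from each switch the edge containing the head. The degree vector of the selected edges is the indegree vector plus a fixed vector. Let $X_0$ consist of $Y_0$ and the edges selected by an orientation with all indegrees equal.

Given $x$, choose $Y'\subseteq Y$ with $Km+\Sigma x/k$ edges. The vector $x-d_{Y'}+d_{Y_0}$ has sum zero and norm at most $K+K_1$. Apply (\ref{orient}) to it, and add the selected edges to $Y'$ to get $X'$. \qed

\medskip

The next lemma is a variant of the templates of Montgomery \cite{Mo}.

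\begin{lemma}\label{template}
Let $W$ be a sufficiently large finite set, let $T_0\subseteq W$, and let $Y$ be disjoint from $W$ with $|Y|=h|W|$. There is a bipartite graph of maximum degree at most $2h+2$, between a set $\mathcal Z$ of {\rm nodes} and $W\cup Y$, which has a perfect matching between $\mathcal Z$ and $(W\cup Y)\setminus T$ for every $T\subseteq W$ with $|T|=|T_0|$.
\end{lemma}

\pf Partition $W\cup Y$ into sets $Y_w$ of size $h+1$ with $w\in Y_w$, for $w\in W$. Place $\Gamma=\Gamma^1_{|W|}$ on $W$. For each edge $uv$ of $\Gamma$ take a node adjacent to $Y_u\cup Y_v$, and for each $w\in W\setminus T_0$ take a node adjacent to $Y_w$. Given $T$, apply (\ref{orient}) to the indicator vector of $T_0$ minus that of $T$. Send each node of the first kind to the set of its head, and each node of the second kind to its own set. Then $Y_w$ receives exactly $|Y_w\setminus T|$ nodes, each adjacent to all of $Y_w$. \qed

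\section{Approximate 1-factorizations}

In this section we show that a regular linked $k$-graph can be almost decomposed into perfect matchings. We need two known results. The second is a special case of the absorbing lemma of Lo and Markstr\"om, which builds on \cite{HPS}.

\begin{lemma}[Pippenger and Spencer \cite{PS}]\label{nibble}
For $\zeta>0$ there is $\zeta'>0$ such that every $k$-graph $G$ with $\delta_1(G)\ge(1-\zeta')\Delta_1(G)$ and $\Delta_2(G)\le\zeta'\Delta_1(G)$ can be decomposed into at most $(1+\zeta)\Delta_1(G)$ matchings.
\end{lemma}

\begin{lemma}[Lo and Markstr\"om \cite{LM}]\label{absorb}
For $\alpha>0$ there is $\alpha'>0$ such that, for large $m$, every $\alpha$-linked $k$-graph $G$ on $m$ vertices has a set $U$ of at most $\alpha m$ vertices with the following property: $G[U\cup W]$ has a perfect matching for every $W\subseteq V(G)\setminus U$ with $|W|\le\alpha' m$ and $k\mid |W|$.
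\end{lemma}

A $k$-graph on $m$ vertices is {\it $\eta$-even} if any two of its vertex degrees differ by at most $\eta m^{k-1}$.

\begin{lemma}\label{onePM}
For $\varepsilon>0$ there is $\eta>0$ such that, for large $m$ with $k\mid m$, every $\varepsilon$-linked $\eta$-even $k$-graph $G$ on $m$ vertices has a perfect matching.
\end{lemma}

\pf Let $\alpha,\eta\ll\varepsilon$, take $U$ and $\alpha'$ from Lemma~\ref{absorb}, and let $G'=G[V(G)\setminus U]$. Then $G'$ is $(\varepsilon/2)$-linked, and its degrees differ by at most $(\alpha+\eta)m^{k-1}$. Lemma~\ref{frac} with $x(v)=\Delta_1(G')-d_{G'}(v)$ gives a function $g$ with $|g|\le 1/2$. Keep each edge $e$ of $G'$ independently with probability $(1+g(e))/2$. With high probability all vertex degrees are $(1/2+o(1))\Delta_1(G')$, while all pair degrees are $O(m^{k-2})$. The largest of the matchings given by Lemma~\ref{nibble} misses at most $\alpha' m$ vertices of $G'$, and these are absorbed by $U$. \qed

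\begin{lemma}\label{approx}
Let $\varepsilon,\gamma>0$, and let $n$ be sufficiently large with $k\mid n$. Then every $D$-regular $\varepsilon$-linked $k$-graph $H$ on $n$ vertices has at least $D-\gamma n^{k-1}$ edge-disjoint perfect matchings.
\end{lemma}

\pf Let $1/n\ll\zeta\ll\alpha\ll p\ll\varepsilon,\gamma$. Keeping each edge with probability $p$, we find an $(\varepsilon p^2/2)$-linked subgraph $R$ with all degrees $(p+o(1))D$. By Lemma~\ref{nibble}, $H-R$ decomposes into $r$ matchings, where $(1-p-o(1))D\le r\le(1+\zeta^2)\Delta_1(H-R)\le D$. Each vertex is missed by at most $2\zeta^2D$ of them. So at most $2\zeta D$ of them miss more than $\zeta n$ vertices, and we discard those.

We treat the remaining matchings $M$ in turn. Delete each edge of $M$ independently with probability $\alpha$, and let $U$ be the set of vertices that are now uncovered. We wish to complete $M$ by a perfect matching of $R'[U]$, where $R'$ consists of the edges of $R$ not used so far. With high probability each vertex lies in at most $2\alpha D$ of the sets $U$, and we may stop the process if this fails. So $\Delta_1(R-R')\le 2\alpha D$ at every step.

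By McDiarmid's inequality, with probability $1-e^{-\Omega(n)}$ we have $|U|=\alpha n+O(\zeta n)$, and each family $\mathcal S$ of the form $N_{R'}(u)$ or $N_{R'}(u)\cap N_{R'}(v)$ has $\alpha^{k-1}|\mathcal S|+O(\zeta n^{k-1})$ members inside $U$. Then $R'[U]$ is $(\varepsilon p^2/4)$-linked and $O(\alpha)$-even, and it has a perfect matching by Lemma~\ref{onePM}. Hence with high probability all steps succeed, and we obtain at least $(1-p-3\zeta)D$ perfect matchings. \qed

\section{Proof of Theorem \ref{general}}

In this section we allow multiple edges, and $L+L'$ is the union of $L$ and $L'$ with multiplicities. All $k$-graphs have vertex set $V=V(H)$, and $L$ {\it lives on} $W$ if all its edges lie in $W$. We write $L\sim L'$ if $d_L=d_{L'}$. A $k$-graph $A$ {\it absorbs} $L_0$ if $A+L$ has a 1-factorization for every $L\sim L_0$. A $k$-graph $X$ {\it splits} $L_0$ into $L_1,\ldots,L_r$ if, for every $L\sim L_0$, $L+X$ has a decomposition into $L_1',\ldots,L_r'$ with $L_i'\sim L_i$ for all $i$. In this case, if $A_i$ absorbs $L_i$ for each $i$, then $X+A_1+\cdots+A_r$ absorbs $L_0$.

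\begin{lemma}\label{PMabsorber}
Let $1/n\ll\gamma\ll\varepsilon$ with $k\mid n$, and let $H$ be a regular $\varepsilon$-linked $k$-graph on $n$ vertices. For every $L_0$ with $\Delta_1(L_0)\le\gamma n^{k-1}$, there is a subgraph $A$ of $H$ with $\Delta_1(A)\le\sqrt\gamma\, n^{k-1}$ that absorbs $L_0$.
\end{lemma}

\pf Let $\eta$ be given by Lemma~\ref{onePM} for $\varepsilon/4$, and choose constants with $\gamma\ll 1/q\ll 1/s\ll\eta,\varepsilon$ and $s\equiv -1\pmod k$. Partition $V$ randomly into $B_0,B_1,\ldots,B_q$. For each $k$-subset $I$ of $\{1,\ldots,q\}$, put $W_I=B_0\cup\bigcup_{i\in I}B_i$. Every $k$-subset of $V$ lies in some $W_I$.

We build $A$ from edge-disjoint pieces, and $G$ always denotes the graph of edges of $H$ not yet used. We shall have $\Delta_1(H-G)\le\sqrt\gamma\,n^{k-1}$ throughout. So we may fix the partition such that $|B_i|=(1+o(1))n/(q+1)$ for all $i$ and such that, whenever $W$ is $V$, $B_0$, or some $W_I$, and $u,v\in V$ are distinct,
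\begin{equation}\label{local}
\mbox{at least $(\varepsilon/2)|W|^{k-1}$ members of $N_G(u)\cap N_G(v)$ lie in $W$.}
\end{equation}

\textbf{Claim 1.~} There is an integer $K=K(\varepsilon)$ with the following property. If $L_1$ lives on $W$, where $W$ is $V$ or some $W_I$, then $G[W]$ has a subgraph $X$ with $\Delta_1(X)\le K$ that splits $L_1$ into two $k$-graphs living on $W$, each of maximum degree at most $\Delta_1(L_1)/2+K$.

\medskip
By the Beck--Fiala theorem \cite{BeF}, every $k$-graph $L$ has a subgraph $L^*$ with $\|d_{L^*}-d_L/2\|\le k$. Take $X_0\subseteq X\subseteq G[W]$ from Lemma~\ref{balance} for vectors of norm at most $2k$. If $L\sim L_1$, then $x=d_{L_1^*}-d_{L^*}$ is such a vector, it is supported on $W$, and $k\mid\Sigma x$. Hence $L^*+X'\sim L_1^*+X_0$ for some $X'\subseteq X$. The complements in $L+X$ and $L_1+X$ then have equal degrees as well. This proves Claim 1.

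\medskip
Put $K_0=2K+1$. Applying Claim 1 for $\lceil\log_2\Delta\rceil$ rounds, we split a $k$-graph of maximum degree at most $\Delta$ into at most $2\Delta$ $k$-graphs of maximum degree at most $K_0$, using edges that form a graph of maximum degree at most $2K\Delta$. Note that $K_0$ does not depend on $s$ or $q$.

\medskip
\textbf{Claim 2.~} If $\Delta_1(L_1)\le K_0$, then $G$ has a subgraph that splits $L_1$ into $k$-graphs $L_I$ living on the sets $W_I$, where the maximum degrees of this subgraph and of all $L_I$ are bounded in terms of $q$.

\medskip
Each $u\notin B_0$ lies in $b={q-1\choose k-1}$ of the sets $W_I$. For each such $u$, choose $(b-1)d_{L_1}(u)$ edges of $G$ consisting of $u$ and $k-1$ vertices of $B_0$. By (\ref{local}) and the greedy argument of Lemma~\ref{switch}, we can do this so that the chosen edges form a graph $Y$ of bounded maximum degree. Given $L\sim L_1$, assign each edge of $L$ to a set $W_I$ containing it. Then assign the edges of $Y$ so that every $u\in W_I\setminus B_0$ has degree exactly $d_{L_1}(u)$ in the graph $L(I)$ assigned to $W_I$. This uses each edge of $Y$ once.

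The vector $d_{L_1(I)}-d_{L(I)}$ is supported on $B_0$, has norm at most $K_0+\Delta_1(Y)$, and has sum divisible by $k$. Fix an index $I_0$. For each $I\ne I_0$, take $X_{0,I}\subseteq X_I\subseteq G[B_0]$ from Lemma~\ref{balance} for such vectors. Then $L(I)+X_I'\sim L_1(I)+X_{0,I}=:L_I$ for some $X_I'\subseteq X_I$. Give all remaining edges of the graphs $X_I$ to the part $I_0$. Its degree vector is then independent of $L$, because the total is. This proves Claim 2.

\medskip
\textbf{Claim 3.~} If $L_1$ lives on $W=W_I$ and $\Delta_1(L_1)\le K_0$, then $G$ has a subgraph of bounded maximum degree that absorbs $L_1$.

\medskip
Let $g=kK_0$ and $p=g(2h+2)$. An edge of any $L\sim L_1$ meets fewer than $g$ other edges. By the Hajnal--Szemer\'edi theorem \cite{HS}, $L$ decomposes into matchings $M_1,\ldots,M_g$ whose sizes differ by at most one. We list them by size, so that $|M_j|$ does not depend on $L$.

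Choose $Y\subseteq V\setminus W$ with $|Y|=h|W|$, and put $U=W\cup Y$. For each $j$, take the template of Lemma~\ref{template} for subsets of $W$ of size $k|M_j|$. It has $|U|-k|M_j|$ nodes, which we identify with a subset $\mathcal Z_j$ of a fixed set $\mathcal Z$ of size $|U|$. The union of the $g$ templates is a bipartite multigraph of maximum degree at most $p$. Add edges to it to obtain a bipartite multigraph $F$ between $\mathcal Z$ and $U$ with
\[
d_F(z)=p+|\{j:z\in\mathcal Z_j\}|\quad (z\in\mathcal Z),\qquad d_F(u)=p+g-d_{L_1}(u)\quad (u\in U).
\]
This is possible because all prescribed degrees are at least $p$ and their sums on the two sides agree. For any $L\sim L_1$, the templates give edge-disjoint matchings $F_1,\ldots,F_g$ of $F$, where $F_j$ joins $\mathcal Z_j$ to $U\setminus V(M_j)$. What remains of $F$ is $p$-regular, so by K\H{o}nig's theorem it decomposes into perfect matchings $F_{g+1},\ldots,F_{g+p}$.

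We now realize $F$ in $G$. Choose disjoint $s$-sets $Z_z\subseteq V\setminus U$, for $z\in\mathcal Z$, in turn. Together with $U$ they will contain $(s+1)|U|\le n/\sqrt q$ vertices. So, by concentration, a random $s$-set $Z_z$ of available vertices is likely to make $G[Z_z+u]$ $(\varepsilon/2)$-linked and $(\eta/2)$-even for each of the at most $p+g$ neighbors $u$ of $z$. As $s$ is large compared with $p+g$, repeated use of Lemma~\ref{onePM} gives edge-disjoint perfect matchings, one of $G[Z_z+u]$ for each edge $zu$ of $F$.

Put $\mathcal Z_j=\mathcal Z$ for $g<j\le g+p$, and let $V_j=V\setminus(U\cup\bigcup_{z\in\mathcal Z_j}Z_z)$. Then $|V_j|\equiv |\mathcal Z_j|-|U|\equiv0\pmod k$ and $|V_j|\ge n-n/\sqrt q$. By Lemma~\ref{onePM} we can take further edge-disjoint perfect matchings $P_j$ of $G[V_j]$, for $j\le g+p$.

The union of all the matchings chosen in $G$ absorbs $L_1$. Indeed, the $j$th perfect matching consists of $P_j$, the matchings that correspond to the edges of $F_j$, and $M_j$ if $j\le g$. This union has maximum degree at most $g+p$, and Claim 3 is proved.

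\medskip
To finish, let $\Delta=\lceil\gamma n^{k-1}\rceil$. Use Claim 1 with $W=V$ to split $L_0$ into at most $2\Delta$ pieces of maximum degree at most $K_0$. Apply Claim 2 to each piece. Use Claim 1 inside the sets $W_I$ to bring the degrees back down to $K_0$, and apply Claim 3 to each resulting piece. The edges used form a graph of maximum degree at most $C\Delta$, where $C$ is independent of $\gamma$. This is less than $\sqrt\gamma\,n^{k-1}$, as required. \qed

\medskip
\noindent {\bf Proof of Theorem~\ref{general}}.
Let $H$ be as in the theorem, let $1/n\ll\gamma\ll\varepsilon$, and put $\Delta=\lfloor\gamma n^{k-1}\rfloor$. Let $L_0$ consist of $\Delta$ copies of a partition of $V$ into $k$-sets, and take $A$ from Lemma~\ref{PMabsorber}. As $A+L_0$ has a 1-factorization, $A$ is regular. So $H-A$ is regular and $(\varepsilon/2)$-linked. By Lemma~\ref{approx}, we can remove perfect matchings from $H-A$ until a $\Delta$-regular graph $L$ remains. Then $L\sim L_0$, so $A+L$ has a 1-factorization. \qed

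\section{Absorbing paths}

From now on $k\ge 3$, and $H$ is as in Theorem~\ref{main2}, with vertex set $V=\{1,\ldots,n\}$. We put $t=D/k$, so $t=\Theta(n^{k-1})$, and we refer to $1,\ldots,t$ as {\it colors}. Each color will become one Hamilton cycle. Constants implicit in $O(\cdot)$ depend only on $k$ and $\varepsilon$ unless we say otherwise.

A {\it tuple} is a sequence of $k-1$ distinct vertices. A {\it path} is a sequence of at least $k-1$ distinct vertices in which any $k$ consecutive vertices form an edge. It is an {\it $a$--$b$ path} if its first and last $k-1$ vertices form the tuples $a$ and $b$, called its {\it ends}. The other vertices form its {\it interior}. An $a$--$b$ path and a $b$--$c$ path that share only the vertices of $b$ combine to an $a$--$c$ path. We use the following two results.

\begin{lemma}[\cite{RRS08}, see also \cite{GGJKO}]\label{connect}
For large $m$, every $k$-graph on $m$ vertices with minimum codegree at least $0.6m$ has a tight Hamilton cycle, and has a spanning $a$--$b$ path for any disjoint tuples $a$ and $b$.
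\end{lemma}

\begin{lemma}[Lo, Piga, and Sanhueza-Matamala \cite{LPS}]\label{cycles}
Let $\ell$ be sufficiently large in terms of $k$, let $\varepsilon>0$, and let $m$ be sufficiently large. If $G$ is a $k$-graph on $m$ vertices with $\delta_{k-1}(G)\ge(2/3+\varepsilon)m$, all vertex degrees divisible by $k$, and $\ell\mid e(G)$, then $G$ has a decomposition into tight cycles of length $\ell$.
\end{lemma}

If $\ell\nmid e(G)$, we can first remove a tight cycle of length between $m-\ell$ and $m$ by Lemma~\ref{connect}, which lowers codegrees by at most 2. So, without the condition on $e(G)$, the graph $G$ still decomposes into tight cycles of length at least $2k$.

A family of subsets of $V$, with repetitions allowed, is {\it $\gamma$-sparse} if every $J\subseteq V$ with $0\le|J|\le k-1$ lies in at most $\gamma n^{k-|J|}$ of its members. For a family of $k$-sets or of $(k-1)$-sets it is enough to check this when $|J|=k-1$. We keep families sparse by a standard random greedy argument, compare \cite{GKLO}.

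\begin{lemma}\label{greedy}
Let $s$ be a positive integer, let $\theta,\gamma>0$, put $C=2^{k+1}s^k/\theta$, and let $n$ be large. Let $(R_i)_{i\le M}$ and $(R_i')_{i\le M}$ be $\gamma$-sparse families. Suppose $s$-sets $Z_1,\ldots,Z_M$ are to be chosen in turn, and that there are at least $\theta{n\choose s}$ admissible choices for $Z_i$ whenever $(R_j\cup Z_j)_{j<i}$ and $(R_j'\cup Z_j)_{j<i}$ are $C\gamma$-sparse. Then the choices can be made so that $(R_i\cup Z_i)_{i\le M}$ and $(R_i'\cup Z_i)_{i\le M}$ are $C\gamma$-sparse.
\end{lemma}

\pf Choose each $Z_i$ uniformly among the admissible sets, and stop if sparseness fails. Fix $J$ with $|J|\le k-1$. Whatever the history, $J\subseteq R_i\cup Z_i$ has probability at most $\theta^{-1}(s/n)^{|J\setminus R_i|}$. Grouping the indices by $J\cap R_i$, we see that these bounds add up to at most $C\gamma n^{k-|J|}/2$. By Chernoff's inequality, $J$ lies in more than $C\gamma n^{k-|J|}$ of the sets $R_i\cup Z_i$ with probability $e^{-\Omega(n)}$. The same holds for the second family, and a union bound completes the proof. \qed

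\medskip

Let $G\subseteq H$, and let $R$ be a set of at most $r$ vertices, where $r$ is a constant. Let $s$ be large in terms of $r$ and $\varepsilon$. An $s$-set $Z$ is {\it good} for $R$ if $Z\cap R=\emptyset$ and every $(k-1)$-subset of $R\cup Z$ forms an edge of $G$ with at least $(2/3+\varepsilon/2)s$ vertices of $Z$. In this case
\begin{equation}\label{good}
\delta_{k-1}(G[R'\cup Z])\ge(2/3+\varepsilon/4)|R'\cup Z|\quad\mbox{for every }R'\subseteq R.
\end{equation}
Suppose $H-G$ is $(\varepsilon/4)$-sparse. By Hoeffding's inequality and a union bound over at most $(r+s)^{k-1}$ subsets, at least $3/4$ of all $s$-sets are good for $R$. Hence at least half of all $s$-sets are good for $R$ and avoid any given set of at most $n/(4s)$ vertices.

The absorber provides one path for each color $c$. This path can give up vertices of a reservoir $W_c$, and together the paths can take in whatever is left of an edge reservoir $X$.

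\begin{lemma}\label{HCabsorber}
Let $1/n\ll\xi\ll\gamma\ll\varepsilon$. Let $X\subseteq H$ be $2\gamma$-sparse, and let $W_1,\ldots,W_t$ be sets of at most $2\gamma n$ vertices such that each vertex lies in between $\gamma t/2$ and $2\gamma t$ of them. Then there are an $O(\gamma)$-sparse graph $A\subseteq H-X$ and, for each color $c$, a set $O_c\supseteq W_c$ and disjoint tuples $a_c,b_c$ in $O_c\setminus W_c$, such that the following hold.
\begin{itemize}
\item[$(i)$] $|O_c|=O(\gamma n)$ for all $c$, each vertex lies in $O(\gamma t)$ of the sets $O_c$, and the family of all $a_c$ and $b_c$ is $\xi$-sparse.
\item[$(ii)$] Suppose $L\subseteq X$ and $U_c\subseteq W_c$ $(c\le t)$ satisfy
\begin{equation}\label{count}
d_X(v)-d_L(v)=k\,|\{c:v\in U_c\}|\quad\mbox{for all }v\in V.
\end{equation}
Then $A\cup L$ has a decomposition into paths $Q_1,\ldots,Q_t$, where $Q_c$ is an $a_c$--$b_c$ path with vertex set $O_c\setminus U_c$.
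\end{itemize}
\end{lemma}

\pf Let $G$ always denote the graph of edges of $H-X$ not yet used. We build $A$ by a bounded number of {\it extensions}. In an extension we are given an $O(\gamma)$-sparse family of {\it roots} $R_i$ of bounded size. In turn, we choose a good set $Z_i$ for $R_i$ that avoids $O(\gamma n)$ specified vertices, and use some edges of $G[R_i\cup Z_i]$. We also allow two roots $R_i,R_i'$, taken from two such families. Then $Z_i$ is good for $R_i\cup R_i'$, and every edge we use lies in $R_i\cup Z_i$ or in $R_i'\cup Z_i$. By Lemma~\ref{greedy} with $\theta=1/2$, an extension can be carried out so that the enlarged roots, and hence the used edges, are $O(\gamma)$-sparse. The size of the sets $Z_i$ may grow from one extension to the next, but it does not depend on $\gamma$.

\medskip
\textbf{Claim 1.~} There are an $O(\gamma)$-sparse graph $A_1\subseteq H-X$ and a list $\mathcal C$ of tight cycles in $X\cup A_1$ with the following properties. The cycles have bounded length at least $2k$, their vertex sets form an $O(\gamma)$-sparse family, and $A_1\cup L$ decomposes into members of $\mathcal C$ for every $L\subseteq X$ with $d_L\equiv d_X\pmod k$.

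\medskip
Consider the following list of sets, called {\it sites}. First come the edges of $X$. Next come the triples $\{u,\lfloor(u+v)/2\rfloor,v\}$ with $v\ge u+2$, in order of decreasing $v-u$. Last come the pairs $\{u,u+1\}$. A pair of vertices lies in at most five of the triples, so the sites form a $3\gamma$-sparse family.

For each pair $\{u,v\}$, list the sites that contain it in the above order, and join any two consecutive ones by a {\it $uv$-link}. A site is in fewer than $k^2$ links, so the links fall into $2k^2$ classes such that links in the same class share no site. Initially put $R_\sigma=\sigma$ for each site $\sigma$. For each class, perform an extension in which a $uv$-link between $\sigma$ and $\sigma'$ has the roots $R_\sigma$ and $R_{\sigma'}$. If $Z$ is the set chosen for this link, take $k-1$ edge-disjoint $uv$-switches in $G[Z\cup\{u,v\}]$, which exist by (\ref{good}), and add $Z$ to both $R_\sigma$ and $R_{\sigma'}$.

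Give one edge of each switch to each of the two sites of its link, and give each edge of $X$ to itself as a site. Let $T_\sigma^0$ be the graph received by $\sigma$. Let $\mathcal T_\sigma$ be the set of all graphs $T$ with $d_T\equiv d_{T^0_\sigma}\pmod k$ that consist of edges of $T_\sigma^0$ and edges of switches on the links at $\sigma$.

Suppose $L\subseteq X$ and $d_L\equiv d_X\pmod k$. We show that $L$ and the switches together decompose into graphs $T_\sigma\in\mathcal T_\sigma$, one for each site. Start with $T_\sigma=T_\sigma^0-(X-L)$, and call $d_{T_\sigma}-d_{T_\sigma^0}\in\mathbb Z_k^V$ the {\it error} at $\sigma$. It is supported on $\sigma$ and has sum zero, and the errors at all sites add up to the zero vector. By exchanging the edges of some switches on a $uv$-link, we can move any multiple of $\one_u-\one_v$ from one of its sites to the other. Go through the sites in order, stopping before the pairs. The error at $\sigma$ is a combination of vectors $\one_u-\one_v$, where $u<v$ are consecutive elements of $\sigma$. Each such $\{u,v\}$ lies in a later site, namely the triple or pair with smallest element $u$ and largest element $v$. So the whole error at $\sigma$ can be moved along links to later sites. In the end, the only errors are multiples of $\one_u-\one_{u+1}$ at the sites $\{u,u+1\}$. As they add up to zero, they all vanish.

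Now perform an extension with the roots $R_\sigma$, obtaining sets $Z_\sigma$. By Lemma~\ref{balance} with $K=k$, we can delete from $G[R_\sigma\cup Z_\sigma]$ a subgraph whose maximum degree is bounded in terms of $k$, so that the remaining graph $A_\sigma$ satisfies $d_{A_\sigma}+d_{T_\sigma^0}\equiv0\pmod k$. We use all edges of $A_\sigma$. For every $T\in\mathcal T_\sigma$, the graph $A_\sigma\cup T$ on $R_\sigma\cup Z_\sigma$ has all degrees divisible by $k$ and minimum codegree at least $(2/3+\varepsilon/8)|R_\sigma\cup Z_\sigma|$. By Lemma~\ref{cycles} and the remark after it, it decomposes into tight cycles of length at least $2k$. Fix one such decomposition for each $\sigma$ and $T$, and let $\mathcal C$ list all cycles that occur. Each site contributes boundedly many. Let $A_1$ be the union of the switches and the graphs $A_\sigma$. This proves Claim 1.

\medskip
For each $L$ as in Claim 1, fix a decomposition of $A_1\cup L$ and call its cycles {\it active}. The rest of $A$ consists of {\it bundles} and of paths joining them. A bundle has an entry tuple $a$, an exit tuple $b$, and a bounded set of colors, and it will supply each of its colors with one $a$--$b$ path. The set $O_c$ records the vertices occupied in color $c$. Initially $O_c=W_c$.

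\medskip
{\it Bundles for cycles.} For each $C\in\mathcal C$, fix two disjoint tuples $x,y$ of consecutive vertices of $C$, both read in the same direction. They cut $C$ into an $x$--$y$ path and a $y$--$x$ path. Two extensions with the roots $V(C)$ give disjoint sets $Z'$ and $Z''$ for each $C$. Choose tuples $a$ in $Z'$ and $b$ in $Z''$. By (\ref{good}) and Lemma~\ref{connect}, we can take four edge-disjoint paths in $G$: an $a$--$x$ path spanning $Z'\cup x$, an $a$--$y$ path spanning $Z'\cup y$, an $x$--$b$ path spanning $x\cup Z''$, and a $y$--$b$ path spanning $y\cup Z''$.

This bundle has two colors. If $C$ is not active, they receive the paths
\[
a\to x\to b\qquad\mbox{and}\qquad a\to y\to b.
\]
If $C$ is active, they receive the paths
\[
a\to x\to y\to b\qquad\mbox{and}\qquad a\to y\to x\to b,
\]
whose middle sections are the two parts of $C$. In both cases, each of the four prepared paths is used once, and $Z'\cup Z''$ is covered in both colors. In the second case the edges of $C$ are used once as well, and each vertex of $C$ is covered in exactly one more color than in the first case.

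We choose the colors of these bundles greedily. Among the colors $c$ for which $O_c$ avoids $V(C)\cup Z'\cup Z''$, take two with $|O_c|$ smallest, and add $V(C)\cup Z'\cup Z''$ to both sets $O_c$. By sparseness, each vertex lies in $O(\gamma t)$ of the sets $O_c$ at all times. So at least $t/2$ colors are available, and $|O_c|$ remains $O(\gamma n)$.

\medskip
{\it Bundles for vertices.} For $v\in V$, let $F_v$ be the set of colors $c$ such that $v\in W_c$, or $v\in V(C)$ for a cycle $C$ whose bundle has the color $c$. Then $\gamma t/2\le|F_v|=O(\gamma t)$. Given $L$ and $(U_c)$ satisfying (\ref{count}), let $I_v\subseteq F_v$ be the set of colors $c$ such that $v\in U_c$, or $v$ lies on a cycle $C$ and on the path that the bundle of $C$ supplies to $c$. The number of active cycles through $v$ is $(d_{A_1}(v)+d_L(v))/k$. So $|I_v|$ equals
\[
\frac{d_{A_1}(v)+d_L(v)}k+|\{c:v\in U_c\}|
\]
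plus a term that does not depend on $L$ or $(U_c)$. By (\ref{count}), $|I_v|$ is therefore the same for all $L$ and $(U_c)$.

For each $v$ in turn, let $Y_v$ consist of the $h|F_v|$ colors with $|O_c|$ smallest among those with $v\notin O_c$, and add $v$ to these sets $O_c$. As before, $|O_c|$ remains $O(\gamma n)$. Take the template of Lemma~\ref{template} on $F_v\cup Y_v$ for subsets of $F_v$ of size $|I_v|$. Each of its nodes $z$ becomes a bundle, whose colors are the neighbors of $z$. There are $O(\gamma t)$ nodes for each vertex, and each color is adjacent to $O(\gamma n)$ nodes in total.

Perform an extension with one root $\{v\}$ for each node $z$ of the template of $v$. Choose the set $Z$ for $z$ outside $O_c$ for all colors $c$ of $z$, and then add $Z$ to these sets $O_c$. Pick disjoint tuples $a,b$ in $Z$. By (\ref{good}) and Lemma~\ref{connect}, we can take edge-disjoint $a$--$b$ paths in $G$, as many as $z$ has colors, such that one of them spans $Z+v$ and the others span $Z$.

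Given $L$ and $(U_c)$, match the nodes of the template of $v$ to $(F_v\cup Y_v)\setminus I_v$. Each node gives its path through $v$ to the color matched with it, and its other paths to its other colors. Thus all these paths are used, and they cover $v$ exactly once in each color of $(F_v\cup Y_v)\setminus I_v$ and in no other color in this way.

\medskip
{\it Joining the bundles.} Choose disjoint tuples $a_c,b_c$ outside $O_c$ for each $c$, and add their vertices to $O_c$. Since $t\le n^{k-1}$, Lemma~\ref{greedy} with empty roots lets us make this family $\xi$-sparse. Order the $O(\gamma n)$ bundles of each color $c$. We join $a_c$ to the entry of the first bundle, the exit of each bundle to the entry of the next, and the last exit to $b_c$. This is done by one extension whose two roots are the tuples to be joined. Each set $Z$ is chosen outside $O_c$ and then added to $O_c$, and Lemma~\ref{connect} gives a joining path with interior $Z$. No edge of this path meets both roots, as $|Z|\ge k$.

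Let $A$ consist of all edges used. Then $(i)$ holds. Given $L$ and $(U_c)$ as in $(ii)$, let $Q_c$ be made of the joining paths of color $c$ and the paths supplied to $c$ by its bundles. By construction, $Q_c$ visits each vertex of $O_c\setminus U_c$ exactly once and no other vertex. The edges of $A_1\cup L$ are used once through the active cycles, and all other edges of $A$ are used once in every case. \qed

\section{Fractional decompositions and random rounding}

Next we cover almost all of the edges outside the absorber by short paths, so that each color $c$ covers almost all vertices outside $O_c$. We first solve the fractional problem, weighting paths by a random walk as in \cite{JKS}, and then round with the following result.

\begin{lemma}[Ehard, Glock, and Joos \cite{EGJ}]\label{EGJ}
Let $r\ge2$, put $\tau=1/(100r^2)$, and let $\Delta$ be sufficiently large. Let $\mathcal H$ be an $r$-graph with $\Delta_1(\mathcal H)\le\Delta$, $\Delta_2(\mathcal H)\le\Delta^{1/2}$, and $e(\mathcal H)\le\exp(\Delta^{\tau^2})$. Let $\mathcal W$ be a set of at most $\exp(\Delta^{\tau^2})$ nonnegative weight functions $\omega$ on the edges of $\mathcal H$, each satisfying $\omega(\mathcal H)\ge\Delta^{3/2}\max_e\omega(e)$. Then $\mathcal H$ has a matching $\mathcal M$ with $\omega(\mathcal M)=(1\pm\Delta^{-\tau})\omega(\mathcal H)/\Delta$ for all $\omega\in\mathcal W$.
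\end{lemma}

\begin{lemma}\label{paths}
Let $1/n\ll\xi\ll\beta\ll\varepsilon$, and let $H'\subseteq H$ be such that $H-H'$ is $\beta$-sparse. Let $V_1,\ldots,V_t$ be sets of at least $(1-\beta)n$ vertices. Suppose that each vertex $v$ lies in $t_v\ge(1-\beta)t$ of them, and that $d_{H'}(v)=kt_v+O(\xi t)$. Then there are families $\mathcal P_c$ of at most $\xi n$ vertex-disjoint paths in $H'[V_c]$, for $c\le t$, such that all these paths are edge-disjoint and the following hold.
\begin{itemize}
\item[$(i)$] The edges of $H'$ that lie on no path form an $O(\xi)$-sparse family, and so do the ends of the paths.
\item[$(ii)$] Each $\mathcal P_c$ misses $O(\xi n)$ vertices of $V_c$, and each vertex $v$ is missed by $O(\xi t)$ of the families $\mathcal P_c$ with $v\in V_c$.
\end{itemize}
\end{lemma}

\pf Put $\lambda_v=d_{H'}(v)/t_v=k+O(\xi)$. We first find functions $f_c$ on $H'[V_c]$ with all values $(1+O(\beta))/t$ such that
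\begin{equation}\label{fc}
\sum_{c:\,e\subseteq V_c}f_c(e)=1\quad(e\in H'),\qquad\qquad\sum_{e\ni v}f_c(e)=\lambda_v\quad(v\in V_c).
\end{equation}
Start with $f_c(e)=1/|\{c':e\subseteq V_{c'}\}|$, which satisfies the first condition. Since $H$ is $kt$-regular, the errors $E(c,v)=\sum_{e\ni v}f_c(e)-\lambda_v$ are $O(\beta)$. Moreover, $\sum_{c:\,v\in V_c}E(c,v)=0$ for each $v$. For each ordered pair $(c,c')$, the graph $H'[V_c\cap V_{c'}]$ is $(0.1/k!)$-linked. Apply Lemma~\ref{frac} to it with $x(v)=E(c,v)/t_v$, subtract the resulting function from $f_c$, and add it to $f_{c'}$. These changes preserve the first condition. Altogether they change $\sum_{e\ni v}f_c(e)$ by
\[
-E(c,v)+\frac1{t_v}\sum_{c':\,v\in V_{c'}}E(c',v)=-E(c,v),
\]
and they change each value $f_c(e)$ by $O(\beta/n^{k-1})=O(\beta/t)$. This gives (\ref{fc}).

Let $\ell=\lceil1/\xi\rceil$. For a $(k-1)$-set $S\subseteq V_c$, put $f_c(S)=\sum_{e\supseteq S}f_c(e)=\Theta(n/t)$. Call $P=(v_1,\ldots,v_\ell)$ a {\it walk} of color $c$ if each $e_i=\{v_i,\ldots,v_{i+k-1}\}$ is an edge of $H'[V_c]$, and give it the weight
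\[
w(c,P)=\frac1{\ell\,k!}\cdot\frac{\prod_{i=1}^{\ell-k+1}f_c(e_i)}{\prod_{i=1}^{\ell-k}f_c(\{v_{i+1},\ldots,v_{i+k-1}\})}=O_\ell(n^{1-\ell}).
\]
Summing over the vertices one at a time from both ends, we see that the walks of color $c$ with a given ordering of an edge $e$ in a given position have total weight $f_c(e)/(\ell\,k!)$. A repeated vertex costs a factor $O_\ell(1/n)$ in the number of walks, so we may restrict the sums below to paths. By (\ref{fc}), the total weight is
\begin{itemize}
\item $\lambda_v/k+o(1)=1+O(\xi)$ for the paths of color $c$ through a given $v\in V_c$;
\item $(\ell-k+1)/\ell+o(1)=1+O(\xi)$ for the paths of all colors through a given $e\in H'$;
\item $(2+o(1))d_{H'}(S)/(k\ell)=\Theta(\xi n)$ for the paths of all colors that have an ordering of a given $(k-1)$-set $S$ as an end.
\end{itemize}

Define a $(2\ell-k+1)$-graph whose vertices are the edges of $H'$ and the pairs $(c,v)$ with $v\in V_c$. A path $P$ of color $c$ gives the edge that consists of the edges of $P$ and the pairs $(c,v)$ with $v\in P$. Here we identify a path with its reverse and add their weights. The edges through any two given vertices of this hypergraph have total weight $O_\ell(1/n)$. Keep each edge independently with probability $n$ times its weight. With high probability, the resulting hypergraph $\mathcal H$ has all degrees $(1+O(\xi))n$ and $\Delta_2(\mathcal H)\le n^{1/3}$, and each $(k-1)$-set is an end of $\Theta(\xi n^2)$ of the paths kept.

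Apply Lemma~\ref{EGJ} with $\Delta=\Delta_1(\mathcal H)$ and the following weight functions. For each $(k-1)$-set $S$, take the indicator of having $S$ as an end. Also take the size of the intersection with $\mathcal S$, where $\mathcal S\subseteq V(\mathcal H)$ is the set of edges of $H'$ containing a given $(k-1)$-set, or the set of pairs $(c,v)$ with $c$ given, or the set of such pairs with $v$ given. Each such $\mathcal S$ has at least $n/2$ elements, so the lemma applies. The resulting matching covers all but an $O(\xi)$ fraction of each $\mathcal S$, and each $(k-1)$-set is an end of $O(\xi n)$ of its paths. Let $\mathcal P_c$ consist of its paths of color $c$. \qed

\section{Proof of Theorem \ref{main2}}

Let $1/n\ll\xi\ll\gamma\ll\varepsilon$, and let $s$ be the size of good sets for roots of size $2k-2$. Put each edge of $H$ into $X$, and each vertex into each of $W_1,\ldots,W_t$, independently with probability $\gamma$. With high probability the hypotheses of Lemma~\ref{HCabsorber} hold, and so do the following for some $\theta=\theta(\gamma)>0$.
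\begin{itemize}
\item[$(1)$] $|W_c|\ge\gamma n/2$ for each $c$, and every $k$-set lies in at least $\gamma^kt/2$ of the sets $W_c$.
\item[$(2)$] For each color $c$ and any disjoint tuples $a,b$, at least $\theta n^s$ $s$-subsets of $W_c$ are the interior of an $a$--$b$ path in $X$.
\end{itemize}
Only (2) needs an explanation. At least half of all $s$-sets are good for $a\cup b$ in $H$, and by Lemma~\ref{connect} each of them is the interior of an $a$--$b$ path in $H$. Fix one path for each. The expected number of these paths with all edges in $X$ and interior in $W_c$ is at least $\gamma^{2s+k-1}{n\choose s}/2$. The choice made for one vertex affects $O(n^{s-1})$ of the paths. Each edge of such a path has $j\ge1$ vertices outside $a\cup b$; there are $O(n^j)$ edges of this kind, and each affects $O(n^{s-j})$ paths. So McDiarmid's inequality gives (2) with failure probability $e^{-\Omega(n)}$ for each $c,a,b$.

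Fix such $X$ and $(W_c)$, and apply Lemma~\ref{HCabsorber}. Taking $L=X$ and all $U_c=\emptyset$, we get a decomposition of $A\cup X$ into $a_c$--$b_c$ paths $Q_c^0$ with vertex sets $O_c$. Let $H'=H-A-X$ and $V_c=V\setminus O_c$, and let $t_v$ count the colors with $v\in V_c$. Interior vertices of a path have degree $k$, and each vertex lies in at most $\xi n^{k-1}$ of the tuples $a_c,b_c$. Hence
\[
d_{H'}(v)=kt-\sum_c d_{Q_c^0}(v)=kt_v+O(\xi t).
\]
So Lemma~\ref{paths} applies with $\beta=O(\gamma)$ and gives families $\mathcal P_c$. We now complete these families in three steps. From here on, implicit constants may also depend on $\gamma$.

First, we assign each edge $e$ of $H'$ that lies on no path to a color $c$ with $e\subseteq W_c$, so that edges of the same color are disjoint. These edges form an $O(\xi)$-sparse family, so by (1) at least $\gamma^kt/4$ colors are available at each step. We take one that has received the fewest edges so far. Then each color receives $O(\xi n)$ edges, which we add to $\mathcal P_c$ as paths on $k$ vertices.

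Second, for each $c$ and each $v\in V_c$ missed by $\mathcal P_c$, we choose $k-2$ unused vertices of $W_c$, and add the tuple they form with $v$ to $\mathcal P_c$ as a path without edges. The roots $\{v\}$ form an $O(\xi)$-sparse family. By Lemma~\ref{greedy}, we can do this so that the ends of all paths in all families $\mathcal P_c$ are still $O(\xi)$-sparse. Now $\mathcal P_c$ consists of $O(\xi n)$ disjoint paths, which cover $V_c$ and $O(\xi n)$ vertices of $W_c$.

Third, we order the paths in $\mathcal P_c$, and join $b_c$ to the first of them, each of them to the next, and the last to $a_c$. For each connection we use a path of unused edges of $X$ whose interior consists of $s$ unused vertices of $W_c$. We apply Lemma~\ref{greedy} with the two tuples $a,b$ to be joined as the roots. As long as the used edges of $X$ are $O(\xi)$-sparse, only $O(\xi n^s)$ sets $Z$ contain a used vertex of $W_c$, or meet a used edge that lies in $a\cup Z$ or in $Z\cup b$. So by (2) there are always at least $\theta n^s/2$ admissible interiors, and all connections can be made.

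We have obtained edge-disjoint $b_c$--$a_c$ paths $P_c$, where the interior of $P_c$ is $V_c\cup U_c$ for some $U_c\subseteq W_c$. They use all edges of $H'$ and all edges of $X-L$, for some $L\subseteq X$. For each $c$, the sum $d_{P_c}(v)+d_{Q_c^0}(v)$ equals $2k$ if $v\in U_c$ and $k$ otherwise. Summing over $c$ gives
\[
D+d_X(v)-d_L(v)=kt+k\,|\{c:v\in U_c\}|,
\]
which is (\ref{count}), since $D=kt$. By Lemma~\ref{HCabsorber}, $A\cup L$ decomposes into $a_c$--$b_c$ paths $Q_c$ with vertex sets $O_c\setminus U_c$. For each $c$, the paths $P_c$ and $Q_c$ together form a tight Hamilton cycle, and these $t$ cycles decompose $H$. \qed

\begin{thebibliography}{99}

\bibitem{BS} R. F. Bailey and B. Stevens, Hamiltonian decompositions of complete $k$-uniform hypergraphs, {\it Discrete Math.} {\bf 310} (2010), 3088--3095.

\bibitem{BF} D. Bal and A. Frieze, Packing tight Hamilton cycles in uniform hypergraphs, {\it SIAM J. Discrete Math.} {\bf 26} (2012), 435--451.

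\bibitem{Ba75} Zs. Baranyai, On the factorization of the complete uniform hypergraph, in {\it Infinite and Finite Sets, Vol. I}, North-Holland, 1975, 91--108.

\bibitem{Ba79} Zs. Baranyai, The edge-coloring of complete hypergraphs I, {\it J. Combin. Theory Ser. B} {\bf 26} (1979), 276--294.

\bibitem{BeF} J. Beck and T. Fiala, ``Integer-making'' theorems, {\it Discrete Appl. Math.} {\bf 3} (1981), 1--8.

\bibitem{Bo88} B. Bollob\'as, The isoperimetric number of random regular graphs, {\it European J. Combin.} {\bf 9} (1988), 241--244.

\bibitem{CKLOT} B. Csaba, D. K\"uhn, A. Lo, D. Osthus, and A. Treglown, Proof of the 1-factorization and Hamilton decomposition conjectures, {\it Mem. Amer. Math. Soc.} {\bf 244} (2016).

\bibitem{DP} M. Delcourt and L. Postle, Refined absorption: a new proof of the existence conjecture, arXiv:2402.17855.

\bibitem{EGJ} S. Ehard, S. Glock, and F. Joos, Pseudorandom hypergraph matchings, {\it Combin. Probab. Comput.} {\bf 29} (2020), 868--885.

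\bibitem{Exact} Exact minimum $d$-degree thresholds for hypergraph perfect matchings, preprint, arXiv:2608.21347.

\bibitem{FKL} A. Frieze, M. Krivelevich, and P.-S. Loh, Packing tight Hamilton cycles in 3-uniform hypergraphs, {\it Random Structures Algorithms} {\bf 40} (2012), 269--300.

\bibitem{GGJKO} S. Glock, S. Gould, F. Joos, D. K\"uhn, and D. Osthus, Counting Hamilton cycles in Dirac hypergraphs, {\it Combin. Probab. Comput.} {\bf 30} (2021), 631--653.

\bibitem{GKLO} S. Glock, D. K\"uhn, A. Lo, and D. Osthus, The existence of designs via iterative absorption: hypergraph $F$-designs for arbitrary $F$, {\it Mem. Amer. Math. Soc.} {\bf 284} (2023).

\bibitem{GKO} S. Glock, D. K\"uhn, and D. Osthus, Extremal aspects of graph and hypergraph decomposition problems, in {\it Surveys in Combinatorics 2021}, Cambridge University Press, 2021, 235--265.

\bibitem{HS} A. Hajnal and E. Szemer\'edi, Proof of a conjecture of P. Erd\H{o}s, in {\it Combinatorial Theory and its Applications II}, North-Holland, 1970, 601--623.

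\bibitem{HPS} H. H\`an, Y. Person, and M. Schacht, On perfect matchings in uniform hypergraphs with large minimum vertex degree, {\it SIAM J. Discrete Math.} {\bf 23} (2009), 732--748.

\bibitem{JLR} S. Janson, T. {\L}uczak, and A. Ruci\'nski, {\it Random Graphs}, Wiley, 2000.

\bibitem{JKS} F. Joos, M. K\"uhn, and B. Sch\"ulke, Decomposing hypergraphs into cycle factors, arXiv:2104.06333.

\bibitem{Ka91} G. O. H. Katona, R\'enyi and the combinatorial search problems, {\it Studia Sci. Math. Hungar.} {\bf 26} (1991), 363--378.

\bibitem{Ke} P. Keevash, The existence of designs II, arXiv:1802.05900.

\bibitem{Kh16} I. Khan, Perfect matchings in 4-uniform hypergraphs, {\it J. Combin. Theory Ser. B} {\bf 116} (2016), 333--366.

\bibitem{LM} A. Lo and K. Markstr\"om, $F$-factors in hypergraphs via absorption, {\it Graphs Combin.} {\bf 31} (2015), 679--712.

\bibitem{LPS} A. Lo, S. Piga, and N. Sanhueza-Matamala, Cycle decompositions in $k$-uniform hypergraphs, {\it J. Combin. Theory Ser. B} {\bf 167} (2024), 55--103.

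\bibitem{LWY} H. Lu, Y. Wang, and X. Yu, Rainbow perfect matchings for 4-uniform hypergraphs, {\it SIAM J. Discrete Math.} {\bf 36} (2022), 1645--1662.

\bibitem{MS} A. Milojevi\'c and B. Sudakov, Perfect matchings in hypergraphs and Feige's inequality, arXiv:2610.10380.

\bibitem{Mo} R. Montgomery, Spanning trees in random graphs, {\it Adv. Math.} {\bf 356} (2019), 106793.

\bibitem{PR} L. Perkovic and B. Reed, Edge coloring regular graphs of high degree, {\it Discrete Math.} {\bf 165/166} (1997), 567--578.

\bibitem{PS23} S. Piga and N. Sanhueza-Matamala, Cycle decompositions in 3-uniform hypergraphs, {\it Combinatorica} {\bf 43} (2023), 1--36.

\bibitem{PS} N. Pippenger and J. Spencer, Asymptotic behavior of the chromatic index for hypergraphs, {\it J. Combin. Theory Ser. A} {\bf 51} (1989), 24--42.

\bibitem{RRS08} V. R\"odl, A. Ruci\'nski, and E. Szemer\'edi, An approximate Dirac-type theorem for $k$-uniform hypergraphs, {\it Combinatorica} {\bf 28} (2008), 229--260.

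\bibitem{RRS09} V. R\"odl, A. Ruci\'nski, and E. Szemer\'edi, Perfect matchings in large uniform hypergraphs with large minimum collective degree, {\it J. Combin. Theory Ser. A} {\bf 116} (2009), 613--636.

\end{thebibliography}

\end{document}
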